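\documentclass[11pt, a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\dx}{\,\mathrm d}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
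\allowdisplaybreaks

\title[Regularization by a constant drift]{Regularization by a constant drift and application to transport equations with half a derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a vector field with slightly more than half a derivative and bounded divergence becomes well-posed in the sense of DiPerna and Lions when almost any constant vector is added to it. More precisely, let $b \in L^q((0,T);W^{s,p}(\TT^d))$ with $s>\max\{1/2,1/p,1/q\}$ have bounded divergence. Then, for almost every $w \in \R^d$, the field $b+w$ has a unique regular Lagrangian flow and bounded solutions of the continuity equation are unique. As a consequence, uniqueness is prevalent among autonomous divergence-free fields of class $C^s$, $s>1/2$, and almost every mean flow suppresses anomalous dissipation for such fields. Counterexamples show that the threshold cannot be lowered in dimension $d \ge 3$. The proof rests on a velocity averaging estimate along the trajectories of the rough field itself.
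\end{abstract}

\maketitle

{\centering \textbf{AMS subject classification.} 34A12, 35Q49, 35A02, 35B65 \par}
\vspace{1em}
\textbf{Keywords.} regular Lagrangian flows, continuity equation, velocity averaging, regularization by noise, prevalence, anomalous dissipation

\section{Introduction}
This article is concerned with the effect of a constant drift on differential equations with rough coefficients. Given a vector field $b \colon (0,T) \times \TT^d \to \R^d$ and a vector $w \in \R^d$, we consider the ordinary differential equation
\begin{equation} \label{eq:ode}
	\begin{cases}
		\partial_t X = b(t,X)+w \\
		X(0) = x
	\end{cases}
\end{equation}
together with the continuity equation
\begin{equation} \label{eq:ce}
	\begin{cases}
		\partial_t u + \dv_x((b+w)u) = 0 \\
		u(0) = u_0.
	\end{cases}
\end{equation}
We ask how much regularity of $b$ is needed if these problems are to be well-posed only for Lebesgue almost every $w$.

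We begin with the theory for a fixed value of $w$. A measurable map $X \colon [0,T] \times \TT^d \to \TT^d$ is called a \textit{regular Lagrangian flow} of $b+w$ if $X(\cdot,x)$ is an absolutely continuous solution of \eqref{eq:ode} for almost every $x$ and if there is a constant $L$ with $X(t,\cdot)_\# \mathrm dx \le L \dx x$ for all $t$. DiPerna and Lions \cite{DL} proved that a unique such flow exists, and that bounded solutions of \eqref{eq:ce} are unique, if $b \in L^1(W^{1,1})$ and $\dv b \in L^1(L^\infty)$. Ambrosio \cite{Am} extended this to fields of bounded variation, and Crippa and De Lellis \cite{CDL} found a quantitative approach based on comparing pairs of trajectories. One full derivative cannot be dispensed with. Uniqueness fails for bounded divergence-free fields \cite{De}, and even for autonomous planar divergence-free fields which are H\"older continuous of every order $s<1$, see \cite{ABC1,ABC2}. H\"older continuous fields can also dissipate a passive scalar in the limit of vanishing diffusivity \cite{CCS,DEIJ,EL}.

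It is a classical question whether such examples are exceptional. In the sense of Baire category they are, by results of Orlicz \cite{Or} and Lions \cite{Li}. These results, however, give no information on a randomly chosen perturbation of a given field. That is the subject of regularization by noise, where the term $tw$ in the integrated form of \eqref{eq:ode} is replaced by a random path. Brownian motion restores uniqueness for bounded fields \cite{Da}, see also \cite{FGP} for the transport equation. Fractional Brownian motion with Hurst parameter $H$ does so for $b \in C^s$ with $s>1-\frac{1}{2H}$. This is due to Catellier and Gubinelli \cite{CG} for $H \in (0,1)$ and to Gerencs\'er \cite{Ge} for non-integer $H>1$. We refer to \cite{GG} for prevalent paths and to \cite{HR} for recent counterexamples. These positive results use a noise which is infinite-dimensional and which supplies fresh randomness on every time interval. They do not apply to a perturbation with finitely many parameters, nor to one which keeps an autonomous equation autonomous. To the best of our knowledge it has remained open whether finitely many parameters suffice for all fields in any Sobolev or H\"older class of order $s<1$.

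We show that the $d$ parameters of a constant vector are enough, and we determine the threshold. Let $p,q \in (1,\infty]$ and
\begin{equation} \label{eq:threshold}
	b \in L^q((0,T);W^{s,p}(\TT^d;\R^d)), \qquad s > \max \Big\{ \frac12, \frac1p, \frac1q \Big\}.
\end{equation}
Our main result, Theorem \ref{thm:main}, states that for almost every $w$ the field $b+w$ has at most one regular Lagrangian flow. This requires no assumption on the divergence. If $\dv b \in L^1(L^\infty)$, then the flow exists and transports every bounded solution of \eqref{eq:ce}. In particular, for H\"older fields the exponent $1/2$ is the value of $1-\frac{1}{2H}$ at $H=1$, although the path $t \mapsto tw$ is entirely predictable. In contrast to the results on noise, we obtain uniqueness in the sense of DiPerna and Lions, and not uniqueness of all integral curves through a given point.

Condition \eqref{eq:threshold} is optimal up to the endpoint, which we do not treat. In dimension $d \ge 3$ and for every $s$ below the threshold, Theorem \ref{thm:sharp} provides a continuous divergence-free field for which uniqueness in \eqref{eq:ce} fails for all $w$ outside a hyperplane. For $s<1/2$ there is a time-dependent example of class $C^s$ in dimension two for which it fails for every $w$.

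The threshold is explained by reading \eqref{eq:ce} as a kinetic equation in which $w$ is the velocity variable. Let $1<p\le 2$ and let $G = G(t,x)$ have spatial frequencies of size $\lambda$. In dual form, the velocity averaging lemma for free transport \cite{DLM,GLPS} says that
\begin{equation} \label{eq:free}
	\int_{\abs{w} \le 1} \int_{\TT^d} \Big\lvert \int_0^1 G(t,x+tw) \dx t \Big\rvert^p \dx x \dx w \lesssim \lambda^{1-p} \int_0^1 \norm{G(t)}_p^p \dx t.
\end{equation}
If $G$ is a Littlewood--Paley block of $\nabla b$, then its integral along a typical line is of size $\lambda^{1/p-s}$, which is summable for $s>1/p$. The idea of exploiting such cancellations along deterministic trajectories is due to Champagnat and Jabin \cite{CJ}, who obtained well-posedness of Newton's equation for forces in $H^{3/4} \cap L^\infty$. Their article and \cite{CG} are the closest predecessors of our method.

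The difficulty is that solutions of \eqref{eq:ode} are not lines. They leave the $\lambda^{-1}$-neighbourhood of a line after a very short time, and the regularity of the flow, which one would need in order to change variables in \eqref{eq:free}, is what we want to prove. We overcome this by an induction on time scales. Estimate \eqref{eq:free} survives as long as neighbouring trajectories stay almost \textit{parallel}, however far from straight they are. Conversely, the averaging estimate on intervals of length $\lambda^{-\theta}$ forces trajectories at distance $\lambda^{-1}$ to stay almost parallel on intervals which are longer by a fixed power of $\lambda$. After finitely many steps we arrive at intervals of length one.

The article is organized as follows. In Section \ref{sec:traj} we introduce the averaged coefficients of a trajectory and show that they control the distance between two trajectories. Section \ref{sec:avg} contains the averaging estimate along rough trajectories, and Section \ref{sec:ind} the induction on time scales. The well-posedness theorem is proven in Section \ref{sec:wp}. In Section \ref{sec:appl} we apply it to the vanishing diffusivity limit and to prevalence. The counterexamples are constructed in Section \ref{sec:sharp}. The appendix gathers the auxiliary results on $p$-variation, almost orthogonality and measure theory.

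Finally, we fix the notation. We write $\TT^d = (\R/2\pi\Z)^d$, regard functions on $\TT^d$ as periodic functions, and lift curves to $\R^d$ when we subtract them. For $0<s<1$ the space $W^{s,p}$ is the Sobolev--Slobodeckij space, with $W^{s,\infty} = C^s$. We set $\DD = \{1,2,4,\dots\}$ and $p' = p/(p-1)$. A dyadic interval is an interval $[j\tau,(j+1)\tau] \subset [0,1]$ with $j \in \N_0$ and $1/\tau \in \DD$. The dyadic subintervals of $J$ of length $\tau$ form the set $\D_\tau(J)$, and $t_I$ denotes the left endpoint of an interval $I$. For a continuous function $F$ on $I$ we put
\begin{equation*}
	[F]_I = \sup_{t_0<\dots<t_n,\; t_j \in I} \Big( \sum_{j=1}^n \abs{F(t_j)-F(t_{j-1})}^p \Big)^{1/p}, \qquad \norm{F}_I = \sup_I \abs{F} + [F]_I.
\end{equation*}
Constants hidden in $\lesssim$ depend only on $d,p,s$ and on further parameters named in the respective statement.

\section{Trajectories and their averaged coefficients} \label{sec:traj}

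In Sections \ref{sec:traj}--\ref{sec:ind} we assume that
\begin{equation} \label{eq:standing}
	T = 1, \qquad 1<p<2, \qquad \frac1p<s<1, \qquad b \in L^p((0,1);W^{s,p}(\TT^d;\R^d)).
\end{equation}
We fix a Borel representative of $b$ and abbreviate
\begin{equation*}
	\beta = s-\frac1p>0, \qquad m(I) = \int_I \norm{b(t)}_{W^{s,p}}^p \dx t.
\end{equation*}
Let $b = \sum_{\lambda \in \DD} b_\lambda$ be a Littlewood--Paley decomposition in $x$. Here $b_1$ has frequencies $\abs{\xi} \le 2$, and $b_\lambda$ has frequencies $\lambda/2 \le \abs{\xi} \le 2\lambda$ for $\lambda \ge 2$. Bernstein's inequality for trigonometric polynomials gives
\begin{equation} \label{eq:bernstein}
	\norm{\partial^\alpha b_\lambda(t)}_p \lesssim (2\lambda)^{\abs{\alpha}} \lambda^{-s} \norm{b(t)}_{W^{s,p}}
\end{equation}
with a constant independent of $\alpha \in \N_0^d$. We treat the field $b$ and its truncations at the same time.

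\begin{definition} \label{def:traj}
Let $I \subset [0,1]$ be a compact interval, $w \in \R^d$ and $\mu \in \DD \cup \{\infty\}$. A continuous curve $\gamma$ on $I$ is a \textit{trajectory of level $\mu$ with drift $w$} if
\begin{equation*}
	\gamma_t = \gamma_{t_I} + (t-t_I)w + \sum_{\lambda \le \mu} \int_{t_I}^t b_\lambda(t',\gamma_{t'}) \dx t' \qquad \text{for all } t \in I.
\end{equation*}
For $\lambda \in \DD$ and $k \in \DD \cup \{\infty\}$ we measure its \textit{averaged coefficients} by
\begin{equation*}
	V_\lambda(\gamma;I) = \sum_{\alpha \in \N_0^d} \frac{\lambda^{-\abs{\alpha}}}{\alpha!} \Big[ \int_{t_I}^{\,\cdot} \partial^\alpha b_\lambda(t,\gamma_t) \dx t \Big]_I, \qquad N_k(\gamma;I) = \sum_{\lambda \le \mu} \min\{\lambda,k\} \, V_\lambda(\gamma;I).
\end{equation*}
\end{definition}

The number $N_k(\gamma;I)$ increases with $k$ and with $I$. It plays the role of $\int_I \norm{\nabla b}_\infty \dx t$ at distances larger than $1/k$, as the next lemma shows. Comparing two solutions by means of a Young integral against the averaged field is an idea from \cite{CG}.

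\begin{lemma} \label{lem:compare}
There is a constant $c_0 = c_0(p) \in (0,\frac12)$ with the following property. Let $k \in \DD \cup \{\infty\}$ and let $\gamma,\gamma'$ be trajectories on $I$ with drifts $w,w'$ and of levels at least $k$. Suppose that $N_k(\gamma;I) \le c_0$ and $N_k(\gamma';I) \le c_0$. Let $D = \gamma'-\gamma$, $t_0 \in I$, and let $r>0$ satisfy $r \ge k^{-1}+\abs{D_{t_0}}+\abs{I}\abs{w'-w}$. Then
\begin{equation*}
	\abs{D_t-D_{t_0}-(t-t_0)(w'-w)} \lesssim r \, \big(N_k(\gamma;I)+N_k(\gamma';I)\big) \qquad \text{for all } t \in I.
\end{equation*}
\end{lemma}

\begin{proof}
Write $R_t = D_t-D_{t_0}-(t-t_0)(w'-w)$ and $N = N_k(\gamma;I)+N_k(\gamma';I)$. Let $I' \subset I$ be an interval with $t_0$ as an endpoint, and suppose that $\norm{D}_{I'} \le 4r$.

If $\lambda>1/(4r)$, then $\min\{\lambda,k\} \ge 1/(4r)$. Estimating the two trajectories separately, we see that these frequencies contribute at most $4rN$ to $[R]_{I'}$. If $\lambda \le 1/(4r)$, then $\lambda \le k$, so that $b_\lambda$ occurs in the equations of both trajectories. We expand the trigonometric polynomial $b_\lambda(t,\cdot)$ in its Taylor series at $\gamma_t$. By Lemma \ref{lem:young} and $4r\lambda \le 1$,
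\begin{align*}
	\Big[ \int_{t_0}^{\,\cdot} \big( b_\lambda(t,\gamma'_t)-b_\lambda(t,\gamma_t) \big) \dx t \Big]_{I'} &\le C_p \sum_{\alpha \ne 0} \frac{(4r)^{\abs{\alpha}}}{\alpha!} \Big[ \int_{t_0}^{\,\cdot} \partial^\alpha b_\lambda(t,\gamma_t) \dx t \Big]_{I'} \\
	&\le 4C_p \, r\lambda \, V_\lambda(\gamma;I).
\end{align*}
Summing over $\lambda$ we obtain
\begin{equation} \label{eq:Rbound}
	[R]_{I'} \le 4(C_p+1) \, rN.
\end{equation}
With $c_0 = (16(C_p+1))^{-1}$ this gives $[R]_{I'} \le r/2$, and hence
\begin{equation*}
	\norm{D}_{I'} \le \abs{D_{t_0}}+2\abs{I}\abs{w'-w}+2[R]_{I'} \le 3r.
\end{equation*}
Since $N<\infty$, the function $D$ has finite $p$-variation. Therefore $\norm{D}_{I'}$ depends continuously on the free endpoint of $I'$, and it is at most $r$ for $I' = \{t_0\}$. It follows that $\norm{D}_{I'} \le 3r$ for every such $I'$, so that \eqref{eq:Rbound} holds for every $I'$.
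\end{proof}

We want to show that $N_\infty$ is small for most members of any family of trajectories which does not concentrate in the phase space $\TT^d \times \R^d$. As nothing is assumed about $\dv b$, we allow the trajectories to be stopped.

\begin{definition} \label{def:ensemble}
An \textit{ensemble of level $\mu$} on a dyadic interval $I$ consists of a finite measure space $(\Omega,P)$, a ball $B \subset \R^d$ of radius one and measurable maps
\begin{equation*}
	\gamma \colon \Omega \to C(I;\TT^d), \qquad w \colon \Omega \to B, \qquad \zeta \colon \Omega \to I
\end{equation*}
such that, almost everywhere, $\gamma$ is a trajectory of level $\mu$ with drift $w$ on $[t_I,\zeta]$, and such that
\begin{equation} \label{eq:compress}
	\int_{\{\zeta \ge t\}} \varphi(\gamma_t,w) \dx P \le \int_{\TT^d \times B} \varphi(z) \dx z
\end{equation}
for all $t \in I$ and all Borel functions $\varphi \ge 0$. The ensemble is \textit{complete} if $\zeta \equiv \max I$. We define
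\begin{equation*}
	\nu_k(I) = \sup \int_\Omega \min\{ N_k(\gamma;[t_I,\zeta]),1 \}^p \dx P,
\end{equation*}
where the supremum runs over the ensembles on $I$ of all levels.
\end{definition}

If $J \subset I$ is dyadic, then the restriction of an ensemble on $I$ to the set $\{\zeta \ge \max J\}$ and to the times in $J$ is a complete ensemble on $J$. We use this without further comment.

The flows of the truncated fields will serve as a reference. Fix $\lambda \in \DD$ and a dyadic interval $I$. For $z = (x,w) \in \TT^d \times \R^d$ let $\gamma^z$ be the trajectory of level $\lambda$ on $I$ with drift $w$ and $\gamma^z_{t_I} = x$. It exists and is unique because the truncated field is smooth in $x$. We put
\begin{equation*}
	n_I(z) = \min\{ N_\lambda(\gamma^z;I),c_0 \}.
\end{equation*}

\begin{lemma} \label{lem:reference}
For all $t \in I$, all Borel functions $\varphi \ge 0$ and all balls $B$ of radius one we have
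\begin{equation*}
	\int_{\{n_I<c_0\}} \varphi(\gamma_t^z,w) \dx z \le 2\int_{\TT^d \times \R^d} \varphi(z) \dx z \qquad \text{and} \qquad \int_{\TT^d \times B} n_I(z)^p \dx z \le 2\nu_\lambda(I).
\end{equation*}
\end{lemma}

\begin{proof}
For fixed $w$ and $t$ the map $x \mapsto \gamma^z_t$ is a diffeomorphism of $\TT^d$. Its Jacobian determinant is
\begin{equation*}
	\exp \Big( \sum_{\lambda' \le \lambda} \int_{t_I}^t \dv b_{\lambda'}(t',\gamma^z_{t'}) \dx t' \Big) \ge \exp\big(-N_\lambda(\gamma^z;[t_I,t])\big),
\end{equation*}
which is at least $1/2$ wherever $N_\lambda(\gamma^z;[t_I,t]) \le c_0$. This proves the first inequality.

The function $t \mapsto N_\lambda(\gamma^z;[t_I,t])$ is continuous, since its increments are bounded by the integrals of the integrable function $\sum_{\lambda' \le \lambda} \sum_\alpha (\lambda')^{1-\abs{\alpha}} \norm{\partial^\alpha b_{\lambda'}(t)}_\infty/\alpha!$. Let $\zeta(z)$ be the largest $t \in I$ at which it is at most $c_0$. Then $N_\lambda(\gamma^z;[t_I,\zeta(z)]) = n_I(z)$. By the bound on the Jacobian, the stopped curves $\gamma^z$ form an ensemble on $\Omega = \TT^d \times B$ with $P = \frac12 \dx z$. The second inequality follows.
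\end{proof}

\section{Velocity averaging along rough trajectories} \label{sec:avg}

In this section $\lambda \in \DD$ is fixed and $\lambda \ge 2$. The spectrum of a function on $\TT^d \times \R^d$ is the support of its Fourier transform in the variables $(\xi,\eta)$ dual to $(x,w)$. For $L \ge 2$ and $\rho>0$ we set
\begin{equation*}
	\Sigma(L,\rho) = \{ (\xi,\eta) \colon \lambda/L \le \abs{\xi} \le L\lambda, \ \abs{\eta} \le L\lambda\rho \}.
\end{equation*}
A function with spectrum in this set varies on the unit scale of the norm
\begin{equation*}
	\abs{h}_\rho = \lambda\abs{h_x}+\lambda\rho\abs{h_w}, \qquad h = (h_x,h_w) \in \R^{2d}.
\end{equation*}
Let $M = 2d+1$ and $\kappa_\rho(h) = \lambda^{2d}\rho^d(1+\abs{h}_\rho)^{-M}$, so that $\norm{\kappa_\rho}_{L^1(\R^{2d})}$ depends only on $d$. By rescaling a fixed Schwartz function we find a kernel $K$ whose Fourier transform equals $1$ on $\Sigma(L,\rho)$ and is supported in $\Sigma(2L,\rho)$, and which satisfies
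\begin{equation} \label{eq:K}
	\abs{K(h)}+\lambda^{-1}\abs{\nabla_x K(h)} \le C_L (1+\abs{h}_\rho)^{-M-1} \kappa_\rho(h).
\end{equation}
Let $A \in L^p(\TT^d \times \R^d)$ have spectrum in $\Sigma(L,\rho)$ and put $A^* = \kappa_\rho * \abs{A}$, where convolutions are taken over $\R^{2d}$. We have $A = K*A$ and $\kappa_\rho(h+h') \le (1+\abs{h}_\rho)^M\kappa_\rho(h')$. Consequently,
\begin{equation} \label{eq:peetre}
	\abs{A(z+h)}+\lambda^{-1}\abs{\nabla_x A(z+h)} \le C_L (1+\abs{h}_\rho)^M A^*(z), \qquad \norm{A^*}_p \lesssim \norm{A}_p.
\end{equation}

We write $\Gamma_\sigma(x,w) = (x+\sigma w,w)$ for the free flow and $Z_t = (\gamma_t,w)$ for the state of a trajectory. Under the free flow, the value of $A$ at time $t_I+\sigma$ equals the value of $A \circ \Gamma_\sigma$ at time $t_I$, and the spectrum of $A \circ \Gamma_\sigma$ is a sheared copy of that of $A$. The following lemma is a substitute for this fact.

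\begin{lemma} \label{lem:transfer}
Let $L \ge 2$, $\Lambda \ge 1$, let $I$ be a dyadic interval with $\rho \le \abs{I} \le \Lambda\rho$, and let $t = t_I+\sigma \in I$. To every $A \in L^p(\TT^d \times \R^d)$ with spectrum in $\Sigma(L,\rho)$ one can assign a function $\T_{I,t}A$ with the following properties, in which the constants may depend on $L$.
\begin{enumerate}[(i)]
	\item We have $\norm{\T_{I,t}A}_p \lesssim \norm{A}_p$, and the spectrum of $\T_{I,t}A$ is contained in
	\begin{equation*}
		\{ (\xi,\eta) \colon (\xi,\eta-\sigma\xi) \in \Sigma(2L,\rho) \} \subset \Sigma(4L,\abs{I}).
	\end{equation*}
	\item Every trajectory $\gamma$ on $I$ of level at least $\lambda$ with $N_\lambda(\gamma;I) \le c_0$ satisfies
	\begin{equation*}
		\abs{A(Z_t)-\T_{I,t}A(Z_{t_I})} \lesssim \Lambda^{M+1} \, \delta \, A^*(Z_t),
	\end{equation*}
	where
	\begin{equation} \label{eq:delta}
		\delta = \min\{N_\lambda(\gamma;I),1\} + \int_{\R^{2d}} \kappa_\rho(h) \, n_I(Z_{t_I}-\Gamma_{-\sigma}h) \dx h.
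	\end{equation}
	\item We have $\delta \lesssim 1$, and $\int_\Omega \delta^p \dx P \lesssim \nu_\lambda(I)$ for every complete ensemble on $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z = (x,w)$ let $H(z) = A(\gamma^z_t,w)$ if $n_I(z)<c_0$, and $H(z) = 0$ otherwise. We define
\begin{equation*}
	\T_{I,t}A(z) = \int_{\R^{2d}} K(h) \, H(z-\Gamma_{-\sigma}h) \dx h.
\end{equation*}
Lemma \ref{lem:reference} gives $\norm{H}_p^p \le 2\norm{A}_p^p$, and the Fourier transform of $\T_{I,t}A$ is $\hat K(\xi,\eta-\sigma\xi)\hat H(\xi,\eta)$. This proves (i).

For (ii) we use $A = K*A$ to write
\begin{equation} \label{eq:commutator}
	\T_{I,t}A(Z_{t_I})-A(Z_t) = \int_{\R^{2d}} K(h) \big( H(Z_{t_I}-\Gamma_{-\sigma}h)-A(Z_t-h) \big) \dx h.
\end{equation}
Fix $h$ and let $z = Z_{t_I}-\Gamma_{-\sigma}h = (\gamma_{t_I}-h_x+\sigma h_w,\,w-h_w)$. We claim that
\begin{equation} \label{eq:pointwise}
	\abs{H(z)-A(Z_t-h)} \lesssim \Lambda^{M+1}(1+\abs{h}_\rho)^{M+1} \big( N_\lambda(\gamma;I)+n_I(z) \big) A^*(Z_t).
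\end{equation}
If $n_I(z) = c_0$, then $H(z) = 0$ and the claim follows from \eqref{eq:peetre}. If $n_I(z)<c_0$, we apply Lemma \ref{lem:compare} to $\gamma$ and $\gamma^z$ with $k = \lambda$, $t_0 = t_I$ and $r = 2\Lambda\lambda^{-1}(1+\abs{h}_\rho)$. It shows that $\gamma^z_t = \gamma_t-h_x+y$, where
\begin{equation*}
	\lambda\abs{y} \lesssim \Lambda(1+\abs{h}_\rho)\big( N_\lambda(\gamma;I)+n_I(z) \big) \lesssim \Lambda(1+\abs{h}_\rho).
\end{equation*}
Thus $H(z) = A(Z_t-h+(y,0))$, and \eqref{eq:pointwise} follows from the mean value theorem and the gradient bound in \eqref{eq:peetre}. Inserting \eqref{eq:pointwise} and \eqref{eq:K} into \eqref{eq:commutator} we obtain (ii).

The bound $\delta \lesssim 1$ is clear. For a complete ensemble and fixed $h$, condition \eqref{eq:compress} and Lemma \ref{lem:reference} yield
\begin{equation*}
	\int_\Omega n_I(Z_{t_I}-\Gamma_{-\sigma}h)^p \dx P \le \int_{\TT^d \times (B-h_w)} n_I(z)^p \dx z \le 2\nu_\lambda(I).
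\end{equation*}
Now (iii) is a consequence of Minkowski's inequality.
\end{proof}

We iterate this lemma along a tree of intervals. The main terms are summed by orthogonality. The error terms carry the small factor $\delta$ and can be summed by H\"older's inequality. We say that $G = G(t,x)$ has \textit{frequency $\lambda$} if $G(t,\cdot)$ has frequencies $\lambda/2 \le \abs{\xi} \le 2\lambda$ for all $t$.

\begin{prop} \label{prop:averaging}
Let $n \in \N$, $\Lambda \in \DD$, and let $J$ be a dyadic interval with $1 \le \lambda\abs{J} \le \Lambda^n$. Put $\rho_j = \min\{\Lambda^j/\lambda,\abs{J}\}$ and $M_1 = (M+1)p'+1$. For every complete ensemble on $J$ of level at least $\lambda$ there is a measurable set $\Omega_0 \subset \Omega$ with
\begin{equation} \label{eq:badset}
	P(\Omega_0) \lesssim \Lambda^{M_1} \sum_{j=0}^n \ \sum_{I \in \D_{\rho_j}(J)} \nu_\lambda(I)
\end{equation}
such that every $G \in L^p(J \times \TT^d)$ of frequency $\lambda$ satisfies
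\begin{equation} \label{eq:averaging}
	\int_{\Omega \setminus \Omega_0} \Big\lvert \int_J G(t,\gamma_t) \dx t \Big\rvert^p \dx P \lesssim \lambda^{1-p} \int_J \norm{G(t)}_p^p \dx t.
\end{equation}
The constants depend only on $d,p$ and $n$.
\end{prop}

\begin{proof}
Denote the right-hand side of \eqref{eq:averaging} by $S$. Choose a Schwartz function $\chi$ on $\R^d$ with $\chi \ge 1$ on $B$ and with $\hat\chi$ supported in the unit ball. It can be taken to be a translate of a fixed function. Then $A_t(x,w) = \chi(w)G(t,x)$ has spectrum in $\Sigma(2,1/\lambda)$.

\medskip\noindent
\textbf{Step 1: The main term.} For $I \in \D_{\rho_j}(J)$ we define recursively
\begin{equation*}
	A^0_I = \int_I \T_{I,t}A_t \dx t, \qquad A^j_I = \sum_{I' \in \D_{\rho_{j-1}}(I)} \T_{I,t_{I'}} A^{j-1}_{I'} \quad (1 \le j \le n).
\end{equation*}
Here Lemma \ref{lem:transfer} is used with $L = 2 \cdot 4^j$, with $\rho = 1/\lambda$ for $j = 0$, and with $\rho = \rho_{j-1}$ for $j \ge 1$. This is legitimate since, by induction, $A^j_I$ has spectrum in $\Sigma(2\cdot 4^{j+1},\rho_j)$. The intervals of generation $0$ have length $1/\lambda$, so H\"older's inequality gives $\sum_I \|A^0_I\|_p^p \lesssim S$. For $j \ge 1$ the numbers $t_{I'}-t_I$ are distinct multiples of $\rho_{j-1}$. Hence Lemma \ref{lem:transfer} (i) and Lemma \ref{lem:orth} imply $\|A^j_I\|_p^p \lesssim \sum_{I'} \|A^{j-1}_{I'}\|_p^p$. We conclude that
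\begin{equation} \label{eq:mainterms}
	\sum_{I \in \D_{\rho_j}(J)} \|A^j_I\|_p^p \lesssim S \qquad \text{for } 0 \le j \le n.
\end{equation}
In particular, $\int_\Omega \abs{A^n_J(Z_{t_J})}^p \dx P \lesssim S$ by \eqref{eq:compress}.

\medskip\noindent
\textbf{Step 2: The exceptional set.} We label the above applications of Lemma \ref{lem:transfer} by the points $e$ of a measure space $\mathcal E$. It consists of
\begin{itemize}
	\item the interval $J$ with the measure $\lambda \dx t$, where for $e = t$ we let $I_e \in \D_{\rho_0}(J)$ be the interval containing $t$ and put $t_e = t$, $A_e = \lambda^{-1}A_t$;
	\item the triples $e = (j,I,I')$ with $1 \le j \le n$, $I \in \D_{\rho_j}(J)$ and $I' \in \D_{\rho_{j-1}}(I)$, with the counting measure, where $I_e = I$, $t_e = t_{I'}$ and $A_e = A^{j-1}_{I'}$.
\end{itemize}
Let $\delta_e$ be the corresponding function \eqref{eq:delta} on $\Omega$. It does not depend on $G$. We set
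\begin{equation*}
	\Theta = \int_{\mathcal E} \delta_e^p \dx e, \qquad \Omega_0 = \big\{ \Theta>c_0^p\Lambda^{-(M+1)p'} \big\}.
\end{equation*}
For each generation $j$ and each $I \in \D_{\rho_j}(J)$, the labels belonging to $I$ have total measure between $1$ and $\Lambda$. The upper bound, Lemma \ref{lem:transfer} (iii) and Chebyshev's inequality prove \eqref{eq:badset}. The lower bound shows that $\Theta \ge \min\{N_\lambda(\gamma;I),1\}^p$. Outside $\Omega_0$ we therefore have $N_\lambda(\gamma;I_e) \le c_0$ for all $e$.

\medskip\noindent
\textbf{Step 3: The error terms.} By telescoping,
\begin{equation*}
	\chi(w)\int_J G(t,\gamma_t) \dx t - A^n_J(Z_{t_J}) = \int_{\mathcal E} \big( A_e(Z_{t_e})-\T_{I_e,t_e}A_e(Z_{t_{I_e}}) \big) \dx e.
\end{equation*}
Since $p'>p$ and $\delta_e \lesssim 1$, we have $\delta_e^{p'} \lesssim \delta_e^p$. Outside $\Omega_0$, Lemma \ref{lem:transfer} (ii) and H\"older's inequality bound the right-hand side by a constant times
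\begin{equation*}
	\Lambda^{M+1}\Theta^{1/p'} \Big( \int_{\mathcal E} A_e^*(Z_{t_e})^p \dx e \Big)^{1/p} \le \Big( \int_{\mathcal E} A_e^*(Z_{t_e})^p \dx e \Big)^{1/p}.
\end{equation*}
Finally, \eqref{eq:compress}, \eqref{eq:peetre} and \eqref{eq:mainterms} give
\begin{equation*}
	\int_\Omega \int_{\mathcal E} A_e^*(Z_{t_e})^p \dx e \dx P \lesssim \int_{\mathcal E} \norm{A_e}_p^p \dx e \lesssim S.
\end{equation*}
Together with Step 1 and $\chi(w) \ge 1$ this proves \eqref{eq:averaging}.
\end{proof}

\section{Induction on time scales} \label{sec:ind}

We now combine the averaging estimate with the definition of $\nu_k$ to obtain our central a priori bound.

\begin{theorem} \label{thm:apriori}
Assume \eqref{eq:standing}. There are constants $C,c>0$, depending only on $d,p,s$, such that
\begin{equation*}
	\nu_\infty(I) \le C \abs{I}^c \int_I \norm{b(t)}_{W^{s,p}}^p \dx t
\end{equation*}
for every dyadic interval $I$.
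\end{theorem}

For $\theta \in [0,1]$ we consider the following two statements. In both of them the constants may depend on $d,p,s$ and $\theta$.
\begin{itemize}[leftmargin=3.5em]
	\item[$(\mathrm N_\theta)$] There is $c>0$ such that $\nu_k(I) \lesssim \abs{I}^c m(I)$ for all $k \in \DD$ and all dyadic intervals $I$ with $\abs{I} \le k^{-\theta}$.
	\item[$(\mathrm A_\theta)$] There is $c>0$ with the following property. Let $2 \le \lambda \in \DD$, let $J$ be dyadic with $\abs{J} \le \lambda^{-\theta}$, and consider a complete ensemble on $J$ of level at least $\lambda$. Then there is a set $\Omega_0$ with $P(\Omega_0) \lesssim \abs{J}^c m(J)$ such that
	\begin{equation} \label{eq:Atheta}
		\int_{\Omega \setminus \Omega_0} \Big\lvert \int_J G(t,\gamma_t) \dx t \Big\rvert^p \dx P \lesssim \min\{\abs{J},\lambda^{-1}\}^{p-1} \int_J \norm{G(t)}_p^p \dx t
	\end{equation}
	for all $G$ of frequency $\lambda$.
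\end{itemize}

\begin{remark} \label{rem:trivial}
If $\abs{J} \le 1/\lambda$, then \eqref{eq:Atheta} holds with $\Omega_0 = \emptyset$ for every $\lambda \in \DD$ and without any condition on the frequencies of $G$. This follows from H\"older's inequality and \eqref{eq:compress}. In particular, $(\mathrm A_1)$ is true.
\end{remark}

\begin{lemma} \label{lem:NtoA}
For $\theta \in (0,1]$, statement $(\mathrm N_\theta)$ implies $(\mathrm A_\theta)$.
\end{lemma}

\begin{proof}
We may assume that $1/\lambda<\abs{J} \le \lambda^{-\theta}$. Let $c$ be the exponent in $(\mathrm N_\theta)$, and put $\epsilon = c/(2M_1)$ and $n = \lceil 1/(\epsilon\theta) \rceil$. Choose $\Lambda \in \DD$ with $\abs{J}^{-\epsilon} \le \Lambda<2\abs{J}^{-\epsilon}$. Then $\lambda\abs{J} \le \abs{J}^{-1/\theta} \le \Lambda^n$, and Proposition \ref{prop:averaging} applies. Every interval $I$ in \eqref{eq:badset} satisfies $\abs{I} \le \abs{J} \le \lambda^{-\theta}$, whence
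\begin{equation*}
	P(\Omega_0) \lesssim \Lambda^{M_1}(n+1)\abs{J}^c m(J) \lesssim \abs{J}^{c/2} m(J). \qedhere
\end{equation*}
\end{proof}

\begin{lemma} \label{lem:AtoN}
For $\theta \in (0,1]$, statement $(\mathrm A_\theta)$ implies $(\mathrm N_{\theta'})$ with $\theta' = \max\{\theta-\beta/2,0\}$.
\end{lemma}

\begin{proof}
Let $k \in \DD$, let $I$ be dyadic of length $\tau \le k^{-\theta'}$, and fix an ensemble of level $\mu$ on $I$. For $\lambda \in \DD$ let $\tau_\lambda$ be the largest dyadic length not exceeding $\min\{\tau,\lambda^{-\theta}\}$. For each $\lambda \le \mu$ and each dyadic $J \subset I$ with $\abs{J} \le \tau_\lambda$ we apply \eqref{eq:Atheta} to the restriction of the ensemble to $J$, using Remark \ref{rem:trivial} if $\abs{J} \le 1/\lambda$ and $(\mathrm A_\theta)$ otherwise. The union $\Omega_1$ of all the exceptional sets satisfies
\begin{equation} \label{eq:Omega1}
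	P(\Omega_1) \lesssim m(I)\sum_{\lambda \in \DD} \tau_\lambda^c \le m(I) \, \tau^{c/2} \sum_{\lambda \in \DD} \lambda^{-\theta c/2} \lesssim \tau^{c/2} m(I).
\end{equation}

We write $\norm{\cdot}$ for the norm of $L^p(\Omega \setminus \Omega_1,P)$ and $V_\lambda = V_\lambda(\gamma;[t_I,\zeta])$. To estimate the $p$-variations in $V_\lambda$ we split $I$ into the intervals $I' \in \D_{\tau_\lambda}(I)$ and apply Lemma \ref{lem:dyadic} on each $I' \cap [t_I,\zeta]$. Only dyadic intervals $J$ with $\zeta \ge \max J$ occur there. Thus \eqref{eq:Atheta} with $G = \partial^\alpha b_\lambda$, estimate \eqref{eq:bernstein} and the identity $\sum_\alpha 2^{\abs{\alpha}}/\alpha! = e^{2d}$ yield
\begin{align*}
	\norm{V_\lambda} &\lesssim \lambda^{-s} \sum_{I' \in \D_{\tau_\lambda}(I)} m(I')^{1/p} \sum_{\rho \le \tau_\lambda} \min\{\rho,\lambda^{-1}\}^{1/p'} \\
	&\le \lambda^{-s} \Big( \frac{\tau}{\tau_\lambda} \Big)^{1/p'} m(I)^{1/p} \sum_{\rho \le \tau_\lambda} \min\{\rho,\lambda^{-1}\}^{1/p'},
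\end{align*}
where $\rho$ runs over the dyadic lengths.

If $\lambda \le 1/\tau$, then $\tau_\lambda = \tau$ and
\begin{equation*}
	\lambda\norm{V_\lambda} \lesssim \lambda^{1-s}\tau^{1/p'} m(I)^{1/p}.
\end{equation*}
The sum of these terms is at most a constant times $\tau^\beta m(I)^{1/p}$. If $\lambda>1/\tau$, then
\begin{equation*}
	\min\{\lambda,k\} \norm{V_\lambda} \lesssim \min\Big\{1,\frac{k}{\lambda}\Big\} (1+\tau\lambda^\theta)^{1/p'} \lambda^{-\beta}\log(2\lambda) \, m(I)^{1/p}.
\end{equation*}
From $\tau \le k^{-\theta'}$ we get $\tau\lambda^\theta \le (\lambda/k)^{\theta'}\lambda^{\beta/2}$. As $\theta' \le 1$ and $p'>2$, it follows that
\begin{equation*}
	\min\Big\{1,\frac{k}{\lambda}\Big\}(1+\tau\lambda^\theta)^{1/p'} \lesssim \lambda^{\beta/4}.
\end{equation*}
Hence the sum over $\lambda>1/\tau$ is at most a constant times $\tau^{\beta/2}m(I)^{1/p}$. Altogether,
\begin{equation*}
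	\int_\Omega \min\{N_k(\gamma;[t_I,\zeta]),1\}^p \dx P \lesssim P(\Omega_1)+\tau^{p\beta/2} m(I),
\end{equation*}
and the claim follows from \eqref{eq:Omega1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
We start from $(\mathrm A_1)$ and apply Lemma \ref{lem:AtoN} and Lemma \ref{lem:NtoA} in turn. Each round lowers $\theta$ by $\beta/2$ until the value $0$ is reached. After at most $\lceil 2/\beta \rceil$ rounds we obtain $(\mathrm N_0)$, which holds for all dyadic intervals, uniformly in $k \in \DD$. The theorem follows by monotone convergence as $k \to \infty$.
\end{proof}

\section{Well-posedness for almost every drift} \label{sec:wp}

By a bounded solution of \eqref{eq:ce} we mean a distributional solution in $L^\infty((0,T) \times \TT^d)$. We always work with its weak-$*$ continuous representative.

\begin{theorem} \label{thm:main}
Let $d \in \N$, $T \in (0,\infty)$, $p,q \in (1,\infty]$, $s>\max\{1/2,1/p,1/q\}$ and
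\begin{equation*}
	b \in L^q((0,T);W^{s,p}(\TT^d;\R^d)).
\end{equation*}
There is a Lebesgue null set $E \subset \R^d$ such that the following holds for every $w \notin E$.
\begin{enumerate}[(i)]
	\item Any two regular Lagrangian flows of $b+w$ agree for almost every $x$. For every initial datum, \eqref{eq:ce} has at most one non-negative bounded solution.
	\item If $\dv b \in L^1((0,T);L^\infty(\TT^d))$, then $b+w$ has a regular Lagrangian flow $X_w$. For every $u_0 \in L^\infty(\TT^d)$, problem \eqref{eq:ce} has exactly one bounded solution, and it is given by $u(t) \dx x = X_w(t,\cdot)_\#(u_0 \dx x)$.
	\item If $\dv b = 0$, then $X_w(t,\cdot)$ preserves Lebesgue measure, and $u(t,X_w(t,x)) = u_0(x)$ for every $t$ and almost every $x$. In particular, all Lebesgue norms of $u(t)$ are conserved.
\end{enumerate}
\end{theorem}

\begin{proof}
By rescaling time we may assume that $T = 1$. Choose $p_0 \in (1,2)$ with $p_0 \le \min\{p,q\}$ and $1/p_0<s$, and then $s_0 \in (1/p_0,\min\{s,1\})$. Since $L^q(W^{s,p}) \subset L^{p_0}(W^{s_0,p_0})$, it suffices to prove the theorem under the assumptions \eqref{eq:standing}.

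\medskip\noindent
\textbf{Step 1: Regular curves do not meet.} Let $\mathcal C = C([0,1];\TT^d)$. Denote by $\G_w \subset \mathcal C$ the set of trajectories $\gamma$ of level $\infty$ with drift $w$ for which there is a dyadic length $\tau$ with
\begin{equation} \label{eq:regular}
	N_\infty(\gamma;I) \le c_0 \qquad \text{for all } I \in \D_\tau([0,1]).
\end{equation}
The function $N_\infty(\cdot\,;I)$ is lower semicontinuous on $\mathcal C$, so $\G = \{(\gamma,w) \colon \gamma \in \G_w\}$ is a Borel set. Any two curves in $\G_w$ satisfy \eqref{eq:regular} with a common $\tau$. If they meet at some time in $I \in \D_\tau([0,1])$, then they agree on $I$, as we see by letting $r \to 0$ in Lemma \ref{lem:compare} with $k = \infty$. They then agree on the neighbouring intervals, and so on. Hence the evaluation map $\gamma \mapsto \gamma_t$ is injective on $\G_w$ for every $t$.

By Lemma \ref{lem:descriptive} (i), the set of pairs $(x,w)$ for which some curve in $\G_w$ starts at $x$ is Borel, and this curve is a Borel function of $(x,w)$. We denote it by $X_w(\cdot,x)$.

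\medskip\noindent
\textbf{Step 2: The null set.} We call a finite Borel measure $Q$ on $\mathcal C$ \textit{$w$-admissible} if it is concentrated on integral curves of $b+w$ and if all its time marginals are bounded by Lebesgue measure. The set
\begin{equation*}
	\mathcal Z = \{ (w,Q) \colon Q \text{ is $w$-admissible and } Q(\mathcal C \setminus \G_w)>0 \}
\end{equation*}
is a Borel subset of the product of $\R^d$ with the Polish space of finite measures on $\mathcal C$. Let $E$ be its projection to $\R^d$. By Lemma \ref{lem:descriptive} (ii), the set $E$ is Lebesgue measurable and there is a measurable choice $w \mapsto Q_w$ on $E$ with $(w,Q_w) \in \mathcal Z$.

Let $B$ be a ball of radius one and consider the measure $P(\mathrm d\gamma,\mathrm dw) = Q_w(\mathrm d\gamma)\dx w$ on $\mathcal C \times (E \cap B)$. It satisfies \eqref{eq:compress}. By \eqref{eq:bernstein},
\begin{equation*}
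	\sum_{\mu \in \DD} \int \int_0^1 \Big\lvert b-\sum_{\lambda \le \mu} b_\lambda \Big\rvert(t,\gamma_t) \dx t \dx P<\infty,
\end{equation*}
so that $P$-almost every curve is a trajectory of level $\infty$. Thus $P$ defines a complete ensemble on $[0,1]$. By Theorem \ref{thm:apriori},
\begin{equation} \label{eq:irregular}
	P(\text{\eqref{eq:regular} fails}) \le c_0^{-p} \sum_{I \in \D_\tau([0,1])} \nu_\infty(I) \lesssim \tau^c \, m([0,1]).
\end{equation}
Letting $\tau \to 0$ we find $\int_{E \cap B} Q_w(\mathcal C \setminus \G_w) \dx w = 0$. The integrand is positive, and so $E$ is a null set.

\medskip\noindent
\textbf{Step 3: Uniqueness.} Let $w \notin E$. Then every $w$-admissible measure is concentrated on $\G_w$. If $X$ is a regular Lagrangian flow, a multiple of the image of Lebesgue measure under $x \mapsto X(\cdot,x)$ is $w$-admissible. Hence $X(\cdot,x) = X_w(\cdot,x)$ for almost every $x$. If $u \ge 0$ is a bounded solution of \eqref{eq:ce}, a multiple of the measure provided by Lemma \ref{lem:superposition} is $w$-admissible. This measure is therefore the image of $u_0 \dx x$ under $x \mapsto X_w(\cdot,x)$, and
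\begin{equation} \label{eq:push}
	u(t) \dx x = X_w(t,\cdot)_\#(u_0 \dx x).
\end{equation}
This proves (i).

\medskip\noindent
\textbf{Step 4: Existence.} Suppose that $L = \exp(\norm{\dv b}_{L^1(L^\infty)})$ is finite. Mollifying $b$ with a non-negative kernel and passing to a weak-$*$ limit, we obtain a bounded solution for every bounded datum. For the datum $1$ we obtain a solution $\varrho$ with $L^{-1} \le \varrho \le L$. By Step 3 applied to $\varrho$, the curve $X_w(\cdot,x)$ is defined and solves \eqref{eq:ode} for almost every $x$, and $X_w(t,\cdot)_\# \mathrm dx = \varrho(t) \dx x$. So $X_w$ is a regular Lagrangian flow. If $u$ is any bounded solution, then $u+C\varrho \ge 0$ for some constant $C$, and \eqref{eq:push} follows by linearity. This proves (ii).

If $\dv b = 0$, then $\varrho = 1$. The map $X_w(t,\cdot)$ then preserves Lebesgue measure, and it is injective by Step 1. Hence \eqref{eq:push} implies (iii).
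\end{proof}

The proof also gives regularity of the flow, jointly in the initial point and in the drift.

\begin{coro} \label{cor:lusin}
In the situation of Theorem \ref{thm:main} (ii), let $B \subset \R^d$ be a ball. There are $C,c>0$ such that for every $\epsilon \in (0,1)$ the map $(x,w) \mapsto X_w(\cdot,x) \in C([0,T];\TT^d)$ is Lipschitz continuous with constant $\exp(C\epsilon^{-1/c})$ on a subset of $\TT^d \times B$ whose complement has measure at most $\epsilon$.
\end{coro}

\begin{proof}
We reduce to \eqref{eq:standing} as before and cover $B$ by finitely many balls of radius one. Over each of them, the curves $X_w(\cdot,x)$ with the measure $L^{-1} \dx x \dx w$ form a complete ensemble. As in \eqref{eq:irregular}, there is a dyadic length $\tau$ comparable to $\epsilon^{1/c}$ such that \eqref{eq:regular} holds outside a set of measure $\epsilon$. For two of the remaining curves, Lemma \ref{lem:compare} shows that $\abs{D_t}+\abs{w'-w}$ grows at most by a fixed factor on each of the $1/\tau$ intervals.
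\end{proof}

\begin{remark}
The exceptional set cannot be removed. The fields in \cite{ABC1,ABC2} satisfy the assumptions of Theorem \ref{thm:main}, and uniqueness fails for them at $w = 0$.
\end{remark}

\section{Vanishing diffusivity and prevalence of uniqueness} \label{sec:appl}

Our first application shows that, above the threshold \eqref{eq:threshold}, anomalous dissipation is destroyed by almost every constant mean flow.

\begin{coro} \label{cor:dissipation}
Let $b$ and $E$ be as in Theorem \ref{thm:main} with $\dv b = 0$, and let $w \notin E$ and $u_0 \in L^\infty(\TT^d)$. Let $b^n$ be bounded divergence-free fields with $b^n \to b$ in $L^1((0,T) \times \TT^d)$, let $0<\epsilon_n \to 0$, and let $u^n$ be the finite energy solution of
\begin{equation*}
	\partial_t u^n+(b^n+w) \cdot \nabla u^n = \epsilon_n \Delta u^n, \qquad u^n(0) = u_0.
\end{equation*}
Then, for every $t \in [0,T]$, the functions $u^n(t)$ converge in $L^2(\TT^d)$ to the bounded solution $u(t)$ of \eqref{eq:ce}, and
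\begin{equation*}
	\lim_{n \to \infty} \epsilon_n \int_0^T \norm{\nabla u^n(t)}_2^2 \dx t = 0.
\end{equation*}
\end{coro}

\begin{proof}
By the maximum principle $\abs{u^n} \le \norm{u_0}_\infty$, and by the equation the functions $u^n$ are weakly equicontinuous in time. Every limit point is a bounded solution of \eqref{eq:ce}. Theorem \ref{thm:main} (ii) gives $u^n(t) \rightharpoonup u(t)$ in $L^2$ for all $t$. The energy identity and Theorem \ref{thm:main} (iii) now yield
\begin{equation*}
	\norm{u^n(t)}_2^2+2\epsilon_n\int_0^t \norm{\nabla u^n}_2^2 \dx t' = \norm{u_0}_2^2 = \norm{u(t)}_2^2 \le \liminf_{n \to \infty} \norm{u^n(t)}_2^2.
\end{equation*}
Both assertions follow.
\end{proof}

Following Hunt, Sauer and Yorke \cite{HSY}, a Borel subset $\mathcal S$ of a Banach space is called \textit{shy} if there is a compactly supported probability measure which vanishes on every translate of $\mathcal S$. The complement of a shy set is called \textit{prevalent}. We obtain a measure-theoretic counterpart of the category theorems in \cite{Li,Or}.

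\begin{coro} \label{cor:prevalence}
Let $p \in (1,\infty]$ and $s>\max\{1/2,1/p\}$. In the Banach space of autonomous divergence-free fields $b \in W^{s,p}(\TT^d;\R^d)$, those for which bounded solutions of $\partial_t u+\dv(bu) = 0$ on $(0,T)$ are determined by their initial data form a prevalent set.
\end{coro}

\begin{proof}
Let $\mathcal S$ be the set of fields which admit a non-zero bounded solution with zero datum, and let $(\varphi_j)$ be dense in $L^1((0,T) \times \TT^d)$. Then $\mathcal S$ is the union over $j,n \in \N$ of the sets of fields which admit such a solution with $\abs{u} \le 1$ and $\abs{\int u\varphi_j} \ge 1/n$. These sets are closed by weak-$*$ compactness, so $\mathcal S$ is Borel. By Theorem \ref{thm:main}, the normalized Lebesgue measure on the constant fields of length at most one vanishes on every translate of $\mathcal S$.
\end{proof}

\section{Optimality of the regularity threshold} \label{sec:sharp}

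In this last section we show that none of the three terms in \eqref{eq:threshold} can be lowered.

\begin{theorem} \label{thm:sharp}
Let $T>0$, $p,q \in (1,\infty]$ and $s \in (0,1)$.
\begin{enumerate}[(i)]
	\item Let $d \ge 2$ and $s<\max\{1/2,1/q\}$. There is a continuous divergence-free field $b \in L^q((0,T);W^{s,p}(\TT^d;\R^d))$ such that, for every $w \in \R^d$, problem \eqref{eq:ce} has a non-zero bounded solution with $u_0 = 0$.
	\item Let $d \ge 3$ and $s<\max\{1/2,1/p\}$. There is a continuous autonomous divergence-free field $b \in W^{s,p}(\TT^d;\R^d)$ for which the same holds for every $w$ with $w_3 \ne 0$.
\end{enumerate}
\end{theorem}

We use alternating shear flows of rapidly increasing frequency, in the manner of \cite{DEIJ,EL}. A constant drift would in general average out such a shear. To prevent this, we modulate each shear by a chirp in time, so that it resonates with all drifts in a large ball.

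Fix $\vartheta \in [0,1)$ and a function $\chi \in C_c^\infty((-\frac12,\frac12))$ with $\chi = 1$ on $[-\frac14,\frac14]$. We set $k_n = 2^{n^4}$ for $n \ge 0$, and for $n \ge 1$
\begin{equation*}
	\ell_n = \frac{2^n}{k_{n-1}}, \qquad \omega_n = nk_n, \qquad T_n = 2^{-n}k_n^{-\vartheta}, \qquad a_n = \ell_n \Big( \frac{\omega_n}{2\pi T_n} \Big)^{1/2}.
\end{equation*}
Let $t_n$ be the midpoint of $I_n = [2^{-n},2^{-n+1}]$. Let $e_n$ be the first unit vector of $\R^2$ for odd $n$ and the second one for even $n$. On $\R \times \TT^2$ we define
\begin{equation*}
	g_n(t) = a_n \chi\Big( \frac{t-t_n}{T_n} \Big) \exp\Big( \frac{i\omega_n(t-t_n)^2}{2T_n} \Big), \qquad F_n(t,x) = \operatorname{Re}\big( g_n(t)e^{ik_n x \cdot e_n} \big) \, e_{n-1},
\end{equation*}
and $F = \sum_{n \ge 1} F_n$. Each $F_n$ is smooth, divergence-free and supported in $I_n \times \TT^2$.

We have $a_n = k_n^{-(1-\vartheta)/2+o(1)}$ and $\omega_nT_n \to \infty$. In particular, $F$ is continuous. Moreover, $\abs{F_n} \lesssim a_n$ and $\abs{\nabla_{t,x}F_n} \lesssim a_n\omega_n$, and $F_n$ vanishes outside a time interval of length $T_n$. By interpolation, for every $r \in (1,\infty]$,
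\begin{equation} \label{eq:Fnorm}
	\norm{F_n}_{L^r(\R;W^{s,p}(\TT^2))}+\norm{F_n}_{W^{s,r}(\R \times \TT^2)} \lesssim a_n\omega_n^sT_n^{1/r} = k_n^{s-\frac{1-\vartheta}{2}-\frac{\vartheta}{r}+o(1)}.
\end{equation}
If $s<\max\{1/2,1/r\}$, we can choose $\vartheta$ so that the right-hand side is summable.

The stationary phase formula gives $\lvert \int \chi(y)e^{iR(y-y_0)^2/2} \dx y \rvert = (2\pi/R)^{1/2}(\abs{\chi(y_0)}+O(R^{-1}))$ uniformly in $y_0$. Taking $R = \omega_nT_n$ and $y_0 = -\omega/\omega_n$ we obtain
\begin{equation} \label{eq:chirp}
	\Big\lvert \int_\R g_n(t)e^{i\omega t} \dx t \Big\rvert = (1+o(1)) \, \ell_n \qquad \text{uniformly for } \abs{\omega} \le \omega_n/4.
\end{equation}

\begin{prop} \label{prop:planar}
For every $a \ne 0$ and every $w \in \R^2$, the equation
\begin{equation} \label{eq:planar}
	\partial_t U+\dv((aF+w)U) = 0 \qquad \text{on } (0,\infty) \times \TT^2
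\end{equation}
has a bounded solution with $U(0) = 0$ and $U(t) \ne 0$ for all $t>0$.
\end{prop}

\begin{proof}
In this proof constants may depend on $a$ and $w$. The field $F$ is smooth for $t>0$. If $u$ solves \eqref{eq:planar} there, then $v(t,x) = u(t,x+tw)$ is transported by $aF(t,x+tw)$. During the interval $I_n$ the flow of this field leaves $x \cdot e_n$ unchanged. Its total effect is therefore the shear
\begin{equation*}
	S_n(x) = x+a \operatorname{Re}\Big( e^{ik_nx \cdot e_n} \int_\R g_n(t)e^{ik_ntw \cdot e_n} \dx t \Big) e_{n-1} = x+\ell_n'\sin(k_nx \cdot e_n+\phi_n) \, e_{n-1}
\end{equation*}
with some $\ell_n' \ge 0$ and $\phi_n \in \R$. For $n \ge 4\abs{w}$ we have $\abs{k_nw \cdot e_n} \le \omega_n/4$, so that $\ell_n'/\ell_n \to \abs{a}$ by \eqref{eq:chirp}. The functions $v_n = v(2^{-n},\cdot)$ satisfy $v_n = v_{n-1} \circ S_n$.

Let $n_0$ be large, and let $u$ be the solution for which $v_{n_0}$ is the multiple of $\cos(k_{n_0}x \cdot e_{n_0})$ with $L^2$ norm one. Then $u$ is bounded and $\norm{u(t)}_2 = 1$ for all $t>0$. Furthermore,
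\begin{equation} \label{eq:gradv}
	\norm{\nabla v_n}_2 \le k_{n_0} \prod_{j=n_0+1}^n (1+\ell_j'k_j) \le C^n2^{n^2}k_n \qquad \text{for } n \ge n_0.
\end{equation}
Let $\Pi_n$ be the orthogonal projection onto the frequencies $\xi \in \Z^2$ with $\abs{\xi \cdot e_n}<k_n/2$. Note that $\Pi_{n_0}v_{n_0} = 0$. For $n>n_0$ we decompose $v_{n-1} = f_1+f_2+f_3$, where
\begin{equation*}
	f_1 = \Pi_{n-1}v_{n-1}, \qquad f_2 = (1-\Pi_n)(1-\Pi_{n-1})v_{n-1}, \qquad f_3 = \Pi_n(1-\Pi_{n-1})v_{n-1}.
\end{equation*}
Composition with $S_n$ is an isometry of $L^2$, and $\norm{f_2}_2 \le 2k_n^{-1}\norm{\nabla v_{n-1}}_2$. For $f_3$ we use the expansion in Bessel functions
\begin{equation*}
	e^{i\xi \cdot S_n(x)} = \sum_{j \in \Z} J_j(\ell_n' \, \xi \cdot e_{n-1}) \, e^{ij\phi_n} \, e^{i(\xi+jk_ne_n) \cdot x}.
\end{equation*}
The frequencies of $f_3$ satisfy $\abs{\xi \cdot e_n}<k_n/2$, so only the term $j = 0$ survives the projection $\Pi_n$. They also satisfy $\abs{\xi \cdot e_{n-1}} \ge k_{n-1}/2$. Since $\abs{J_0(y)} \le \abs{y}^{-1/2}$ and $\ell_nk_{n-1} = 2^n$, we get $\norm{\Pi_n(f_3 \circ S_n)}_2 \le C2^{-n/2}$. Together with \eqref{eq:gradv} this shows that
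\begin{equation*}
	\norm{\Pi_nv_n}_2 \le \norm{\Pi_{n-1}v_{n-1}}_2+C^n2^{n^2}\frac{k_{n-1}}{k_n}+C2^{-n/2}.
\end{equation*}
The last two terms are summable and do not depend on $n_0$. If $n_0$ is large enough, then $\norm{\Pi_nv_n}_2 \le 1/2$ for all $n \ge n_0$.

As $u$ and $F$ are bounded, $u$ has a weak limit $u(0)$ as $t \to 0$, and $v_n \rightharpoonup u(0)$. Every fixed frequency lies in the range of $\Pi_n$ for large $n$. Hence $\norm{u(0)}_2 \le 1/2$ by Fatou's lemma. On the other hand, by mollifying $F$ and passing to a weak limit we find a bounded solution $\tilde u$ of \eqref{eq:planar} with $\tilde u(0) = u(0)$ and $\norm{\tilde u(t)}_2 \le 1/2$ for all $t$. The difference $U = u-\tilde u$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
It suffices to consider $d = 2$ in (i) and $d = 3$ in (ii), since fields and solutions can be extended as constants in additional variables. For (i) we choose $\vartheta$ such that \eqref{eq:Fnorm} is summable for $r = q$, take $b = F$ and apply Proposition \ref{prop:planar} with $a = 1$.

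For (ii) we choose $\vartheta$ such that \eqref{eq:Fnorm} is summable for $r = p$. We write the points of $\TT^3$ as $(x,y)$ with $x \in \TT^2$ and $y \in (-\pi,\pi]$, and put
\begin{equation*}
	b(x,y) = (F(\abs{y},x),0).
\end{equation*}
This field is continuous and divergence-free, vanishes for $\abs{y} \ge 1$, and belongs to $W^{s,p}(\TT^3)$. Let $w = (w',w_3)$. By the symmetry $y \mapsto -y$ we may assume that $w_3>0$. Let $U$ be the solution given by Proposition \ref{prop:planar} for the amplitude $1/w_3$ and the drift $w'/w_3$, extended by zero to negative times. Because $U(0) = 0$, the function $(x,y) \mapsto U(y,x)$ is a stationary solution of the continuity equation for $b+w$ in the region $\abs{y}<\pi$. Its product with a bounded function of $y-w_3t$ is again a solution there. Hence
\begin{equation*}
	u(t,x,y) = U(y,x) \, \mathbf 1_{\{0<y<w_3t\}}
\end{equation*}
solves \eqref{eq:ce} on $\TT^3$ for $0 \le t \le 1/w_3$. It vanishes at $t = 0$ and is non-zero at all these positive times. If $T>1/w_3$, we continue it by any bounded solution.
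\end{proof}

\appendix
\section{Appendix}

\begin{lemma} \label{lem:young}
Let $1<p<2$, let $f,g$ be continuous functions of finite $p$-variation on $I$, and let $F$ be absolutely continuous on $I$. Then $\norm{fg}_I \le \norm{f}_I\norm{g}_I$ and
\begin{equation*}
	\Big[ \int_{t_I}^{\,\cdot} g(t)F'(t) \dx t \Big]_I \le C_p \norm{g}_I [F]_I.
\end{equation*}
Moreover, $[g]_{[t,t']}$ is a continuous function of $t \le t'$.
\end{lemma}

\begin{proof}
The first inequality is elementary. The second one is Young's inequality, see \cite[Theorem 6.8]{FV}. For the continuity we refer to \cite[Proposition 5.8]{FV}.
\end{proof}

\begin{lemma} \label{lem:dyadic}
Let $I$ be a dyadic interval, $I' \subset I$ a compact interval and $f \in L^1(I')$. Then
\begin{equation*}
	\Big[ \int_{t_{I'}}^{\,\cdot} f \dx t \Big]_{I'} \le 2\sum_{\rho \le \abs{I}} \Big( \sum_{J \in \D_\rho(I), \; J \subset I'} \Big\lvert \int_J f \dx t \Big\rvert^p \Big)^{1/p},
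\end{equation*}
where $\rho$ runs over the dyadic lengths.
\end{lemma}

\begin{proof}
Up to a null set, each interval of a partition of $I'$ is the union of its maximal dyadic subintervals. At most two of these have the same length, and no dyadic interval is used twice. The claim follows from Minkowski's inequality.
\end{proof}

The next lemma is an instance of a standard interpolation argument, compare \cite[Lemma 6.1]{TVV}. We use the notation of Section \ref{sec:avg}.

\begin{lemma} \label{lem:orth}
Let $1 \le p \le 2$. Suppose that finitely many functions $f_j \in L^p(\TT^d \times \R^d)$, $j \in \Z$, have their spectra in the sets $\{(\xi,\eta) \colon (\xi,\eta-j\rho\xi) \in \Sigma(L,\rho)\}$. Then
\begin{equation*}
	\Big\| \sum_j f_j \Big\|_p^p \le C(d,L) \sum_j \norm{f_j}_p^p.
\end{equation*}
\end{lemma}

\begin{proof}
Let $P_j$ be the Fourier multiplier with symbol $\hat K(\xi,\eta-j\rho\xi)$, so that $P_jf_j = f_j$. Its kernel is $K \circ \Gamma_{j\rho}$, whose $L^1$ norm is bounded in terms of $d$ and $L$. If the supports of the symbols of $P_j$ and $P_{j'}$ meet, then $\abs{j-j'}\rho\lambda/(2L) \le 4L\lambda\rho$, that is, $\abs{j-j'} \le 8L^2$. Thus the map $(g_j) \mapsto \sum_j P_jg_j$ is bounded from $\ell^1(L^1)$ to $L^1$ and, by Plancherel's theorem, from $\ell^2(L^2)$ to $L^2$. We conclude by the Riesz--Thorin theorem.
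\end{proof}

\begin{lemma} \label{lem:superposition}
Let $b \in L^1((0,1) \times \TT^d;\R^d)$ be a Borel field and let $u \ge 0$ be a bounded solution of \eqref{eq:ce}. There is a finite measure on $C([0,1];\TT^d)$ which is concentrated on absolutely continuous integral curves of $b+w$ and whose marginal at each time $t$ is $u(t) \dx x$.
\end{lemma}

\begin{proof}
This is Ambrosio's superposition principle, see \cite[Theorem 3.4]{AC}.
\end{proof}

\begin{lemma} \label{lem:descriptive}
Let $Y$ be a Polish space.
\begin{enumerate}[(i)]
	\item If a continuous map from $Y$ to a Polish space is injective on a Borel set, then the image of this set is Borel and the inverse map is Borel.
	\item If $\mathcal Z \subset \R^d \times Y$ is Borel, then its projection $E$ to $\R^d$ is Lebesgue measurable, and there is a Lebesgue measurable map $E \to Y$ whose graph lies in $\mathcal Z$.
\end{enumerate}
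\end{lemma}

\begin{proof}
These are the theorems of Lusin--Souslin and of Jankov--von Neumann, combined with the universal measurability of analytic sets, see \cite[Theorems 15.1, 18.1 and 21.10]{Ke}.
\end{proof}

\end{document}
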